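\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}[section]
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\NN{\mathcal N}
\def\1{{\bf 1}}
\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}

\begin{document}

\title{Two correlation theorems on divisors of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\tau$ be the divisor function. Throughout the paper $t\geq2$, the set
$\Omega\subset\R^s$ is bounded, convex and of positive volume, and
$\psi_1,\ldots,\psi_t:\Z^s\to\Z$ are affine-linear forms whose linear parts are
pairwise linearly independent. Using the method of Green and Tao \cite{GT10},
Matthiesen \cite{Ma1} evaluated the correlations of $\tau$ along such forms:

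\begin{Thm}
\label{linear}
Suppose that the $\psi_i$ are at least $1$ on $X\Omega$. Then, as $X\to\infty$,
$$
\sum_{n\in X\Omega\cap\Z^s}\prod_{i=1}^t\tau(\psi_i(n))\sim C\vol(\Omega)X^s(\log X)^t,
$$
where $C>0$ is a product of local densities.
\end{Thm}

In \cite{Ma2} she did the same for $r(m)=|\{(x,y)\in\Z^2:\,x^2+y^2=m\}|$.

Much less is known at non-linear arguments. For an irreducible quadratic
polynomial $q$ the asymptotic formula for $\sum_{n\leq X}\tau(q(n))$ is
classical, and Hooley \cite{Ho63} obtained it with a power saving. For a fixed
irreducible polynomial of higher degree only the order of magnitude, due to
Erd\H os \cite{Er}, is available. Irreducible binary forms have been treated up
to degree four, see Daniel \cite{Da} and the recent work of Leung and Pandey
\cite{LP}. This leaves the problem of evaluating the correlations of
$\tau(q(n))$, starting with those of $\tau(n^2+1)$ along arithmetic
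progressions. We know of no earlier asymptotic formula in which the linear parts
of the $\psi_i$ satisfy a linear relation.

Put $\tau(-m)=\tau(m)$, let $v_p$ be the $p$-adic valuation, and give the
$p$-adic integers $\Z_p$ their Haar probability measure. Products over primes
are taken in increasing order. We solve the problem for any number of factors:

\begin{Thm}
\label{divisor}
Let $q_1,\ldots,q_t\in\Z[x]$ be quadratic polynomials, irreducible over $\Q$
and not necessarily distinct, with positive leading coefficients. Then, as
$X\to\infty$,
$$
\sum_{n\in X\Omega\cap\Z^s}\prod_{i=1}^t\tau(q_i(\psi_i(n)))
=\Big(\vol(\Omega)\prod_p\beta_p+o(1)\Big)X^s(2\log X)^t,
$$
where
$$
\beta_p=\Big(1-\frac1p\Big)^t\int_{\Z_p^s}\prod_{i=1}^t\big(1+v_p(q_i(\psi_i(n)))\big)\,dn.
$$
The product converges to a positive limit.
\end{Thm}

For example, for every $k$ there is $C_k>0$ with
$$
\sum_{1\leq n,h\leq X}\ \prod_{j=0}^{k-1}\tau\big((n+jh)^2+1\big)\sim C_kX^2(\log X)^k.
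$$

The main step is to show that $\tau(q(n))$ is Gowers uniform of every order once
the small primes are removed (Lemma \ref{uniform}). A transference argument
replaces our unbounded functions by bounded ones, and reduces the question to
the correlation of $\tau(q(n))$ with nilsequences. In the linear case the
relevant divisors are at most about $\sqrt X$. Here they are as large as $X$,
the length of the sum, and they lie in a set of density zero. So we need a
Type~I estimate which is weighted by the number of roots of $q$ and remains
valid up to a constant factor from the length of the sum. This is Lemma
\ref{typeI}.

For $0\not=m\in\Z_p$ define
$$
r_p(m)=\lim_{j\to\infty}p^{-j}|\{(x,y)\bmod p^j:\,x^2+y^2\equiv m \bmod p^j\}|.
$$

\begin{Thm}
\label{squares}
Let $q_1,\ldots,q_t$ be as in Theorem \ref{divisor}, and suppose that none of
them splits over $\Q(\sqrt{-1})$. Then the number of integer solutions of
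\begin{equation}
\label{system}
x_i^2+y_i^2=q_i(\psi_i(n))\qquad(1\leq i\leq t)
\end{equation}
with $n\in X\Omega$ is
$$
\Big(\pi^t\vol(\Omega)\prod_p\sigma_p+o(1)\Big)X^s,\qquad
\sigma_p=\int_{\Z_p^s}\prod_{i=1}^tr_p(q_i(\psi_i(n)))\,dn.
$$
The product converges. It is positive if (\ref{system}) has, for every $p$, a
solution over $\Z_p$ in which no right-hand side vanishes.
\end{Thm}

With $s=2$ this is a local-global principle for integer points on an
intersection of $t$ quadrics in only $2t+2$ variables.

The condition on the splitting fields cannot be omitted. Every odd divisor of
$n^2+1$ is $1$ modulo $4$, so $r(n^2+1)\geq2\tau(n^2+1)$. If all $q_i$ are
$x^2+1$, Theorem \ref{divisor} therefore gives $\gg X^s(\log X)^t$ solutions.
We also note that in both theorems the polynomials and forms are fixed, and that
we obtain no rate for the error terms.

\section{Proof of Theorem \ref{divisor}}

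Most of the work is common to the two theorems. Let $\chi$ be either the
constant function $1$ or the non-principal character $\chi_4$ modulo $4$, and
put $\kappa=1$ or $\kappa=0$ accordingly. Define
$$
f(m)=\sum_{d\mid m}\chi(d),\qquad f_p(m)=f(p^{v_p(m)}).
$$
Thus $0\leq f\leq\tau$. Only Lemma \ref{nil} is restricted to $\chi=1$. Its
counterpart for $\chi_4$ is Lemma \ref{nil4}.

Let $w\geq8$, and let $q\in\Z[x]$ be quadratic, irreducible over $\Q$ and with
positive leading coefficient. Call $q$ \emph{$w$-good} if no prime $p>w$ divides
its leading coefficient or its discriminant. Call it \emph{$w$-pure} if in
addition it has no root modulo any prime $p\leq w$. When $\chi=\chi_4$, purity
also requires that $q$ does not split over $\Q(\sqrt{-1})$ and that all its
values are $1$ modulo $4$.

For a $w$-pure $q$, let $\chi_q$ be the character of its splitting field and
$\rho(d)$ its number of roots modulo $d$. For $j\geq1$ we have $\rho(p^j)=0$ if
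$p\leq w$, and $\rho(p^j)=1+\chi_q(p)$ if $p>w$. Let $\rho_{Q,b}(d)\leq Q\rho(d)$
be the number of roots of $q(Qx+b)$ modulo $d$. Constants which depend on $q$
may also depend on $w$.

\begin{Lem}
\label{mean}
If $q$ is $w$-pure, then
$$
\sum_{d\leq x}\chi(d)\rho_{Q,b}(d)=c_{Q,b}\,x+O_q(Q^2x^{2/3})
$$
for certain constants $c_{Q,b}$, which vanish when $\chi=\chi_4$.
\end{Lem}
\begin{proof}
Write $\rho_{Q,b}=1*\chi_q*h$. For $p>w$ with $p\nmid Q$ the Euler factor of $h$
is $1-p^{-2z}$. For $p\mid Q$ we have $|h(p^j)|\leq8p^{v_p(Q)}$. Hence
$\sum_d|h(d)|d^{-2/3}\ll_qQ^2$. By the hyperbola method the partial sums of
$\chi*\chi\chi_q$ are $\kappa L(1,\chi_q)x+O_q(x^{1/2})$. Now convolve with
$\chi h$.
\end{proof}

Put $c(q)=c_{1,0}$ if $\chi=1$, and $c(q)=\sum_d\chi(d)\rho(d)/d$ if
$\chi=\chi_4$. The same factorization shows that
\begin{equation}
\label{cq}
c(q)=\prod_p\Big(1-\frac1p\Big)^\kappa\int_{\Z_p}f_p(q(x))\,dx>0.
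\end{equation}

The next lemma will supply our majorants. Its proof uses the decomposition of
Erd\H os \cite{Er}, which also underlies the majorant in \cite{Ma1}.

\begin{Lem}
\label{sieve}
Fix $m,B\geq1$, $w\geq8m$ and an integer $u\geq20m$. For $1\leq i\leq m$ let
$P_i(n)=q_i(L_i(n)+b_i)$, where $q_i$ is a fixed $w$-good polynomial, $L_i$ is a
fixed linear form on $\Z^s$ which is non-zero modulo every $p>w$, and $b_i\ll N$
is an integer. Put $y=N^{1/u}$ and
$$
H(n)=\prod_{w<p\leq y}\prod_{i=1}^mf_p(P_i(n)),\qquad
E_p=\int_{\Z_p^s}\prod_{i=1}^mf_p(P_i(n))\,dn.
$$
Let $\Omega'$ be a convex set of points of size $O(N)$. Let $\A\subseteq\Z^s$ be
a union of residue classes, of density $\alpha$, to a modulus at most $N^{1/10}$
which has no prime factor above $w$. Then for some $\theta=\theta(m,B)>0$,
$$
\sum_{n\in\Omega'\cap\A}H(n)=\big(1+O_{m,B}(e^{-Bu})\big)\,\alpha\vol(\Omega')\prod_{w<p\leq y}E_p+O(N^{s-\theta}),
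$$
where the last implied constant may depend on all the fixed data.
\end{Lem}
\begin{proof}
Let $a=(a_1,\ldots,a_m)$ run over tuples of positive integers composed of primes
in $(w,y]$, and write $|a|=a_1\cdots a_m$ and $f(a)=\prod_if(a_i)$. For $z\leq y$
consider the conditions
$$
v_p(P_i(n))=v_p(a_i)\quad\text{for all }i,\text{ whenever }w<p\leq z\text{ or }p\text{ divides }|a|.
$$
Let $\pi(a,z)$ be their density, and $\NN(a,z)$ the number of $n\in\Omega'\cap\A$
satisfying them.

For $p>w$ the condition $p^j\mid P_i(n)$ has density at most $2p^{-j}$. A union
of classes modulo $k\leq N$ of density $\delta$ has
$\delta\vol(\Omega')+O(kN^{s-1})$ points in $\Omega'$. Suppose $|a|\leq N^{1/10}$.
The conditions at the primes dividing $|a|$ are congruences modulo $|a|^2$, and
we sift by the other primes with level $N^{1/10}$. The fundamental lemma
\cite[Theorem 18.11]{Ko} has relative error $O_m(v^{-v/2})$ at level $z^v$, so
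\begin{equation}
\label{FL}
\NN(a,z)=\big(1+O_{m,B}(e^{-Bu})\big)\alpha\vol(\Omega')\pi(a,z)+O(N^{s-1/2}).
\end{equation}
There are at most $N^{1/10+o(1)}$ such $a$, and $H(n)\leq N^{o(1)}$. Thus the
last term of (\ref{FL}) is negligible in what follows.

Let $B'\geq1$ be large in terms of $m$ and $B$, and put $z_0=e^{4mB'}$ and
$z_v=N^{1/v}$. Suppose $z_0\leq z_v\leq y$, and let $\zeta=B'/\log z_v\leq1/(4m)$.
For $w<p\leq z_v$, inserting the factor $p^{\zeta v_p(P_1\cdots P_m)}$ into the
integral $E_p$ increases it by at most
$$
\sum_{j\geq1}2mp^{-j}(j+1)^m(p^{\zeta mj}-1)\ll_{m,B'}\frac{\zeta\log p}{p}.
$$
Also $E_p\geq1-2m/p$. So Rankin's trick gives
\begin{equation}
\label{rankin}
\sum_{\substack{|a|>N^{1/20}\\ |a|\text{ is }z_v\text{-smooth}}}f(a)\pi(a,z_v)
\ll_{m,B'}e^{-B'v/20}v^{2m}\prod_{w<p\leq y}E_p.
\end{equation}
Let $a(n)$ be the tuple of $(w,y]$-parts of the $P_i(n)$. By (\ref{FL}), and
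(\ref{rankin}) with $v=u$, the $n$ with $|a(n)|\leq N^{1/10}$ produce the
asserted formula. It remains to bound the contribution of the other $n$.

Put $\theta'=1/(20mz_0)$. We discard those $n$ for which some $P_i(n)$ has a
divisor $p^j>N^{\theta'}$ with $j\geq2$ and $w<p\leq y$. Taking $j$ minimal for
each $p$, we see that there are $O(N^{s-\theta'/2})$ of them. For the remaining
$n$, each single prime contributes at most $N^{1/20}$ to $|a(n)|$, and so do the
primes up to $z_0$ together. Let $p_0$ be the least prime for which the
$(w,p_0]$-part $a$ of $a(n)$ has $|a|>N^{1/20}$. Then $|a|\leq N^{1/10}$ and
$p_0>z_0$. Choose the integer $v\geq u$ with $z_{v+1}<p_0\leq z_v$. Since
$|P_i(n)|\leq N^3$, we have $H(n)\leq8^{m(v+1)}f(a)$. Moreover $n$ is counted by
$\NN(a,z_{v+1})$, and $\pi(a,z_{v+1})\ll_m\pi(a,z_v)$ by Mertens' theorem. By
(\ref{FL}) and (\ref{rankin}), these $n$ contribute, apart from a negligible
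term,
$$
\ll_{m,B'}\alpha\vol(\Omega')\prod_{w<p\leq y}E_p\sum_{v\geq u}8^{mv}v^{2m}e^{-B'v/20}.
$$
The last sum is $O(e^{-Bu})$ by the choice of $B'$.
\end{proof}

From now on $N$ is a large prime, and $G_N=\Z/N\Z$ is identified with the
integers in $(-N/2,N/2)$. The Gowers norms of a real function $g$ on $G_N$ are
given by
$$
\|g\|_{U^k}^{2^k}=\E_{x\in G_N,\,h\in G_N^k}\prod_{\omega\in\{0,1\}^k}g(x+\omega\cdot h).
$$
To a $w$-pure $q$ we attach the three functions
\begin{gather*}
F(n)=\frac{f(q(n))}{2c(q)(\log N)^\kappa},\qquad
\nu(n)=\prod_{w<p\leq N^{1/u}}\frac{f_p(q(n))}{\int_{\Z_p}f_p(q(x))\,dx},\\
T_R(n)=\sum_{d\mid q(n)}\lambda_R(d),\qquad
\lambda_R(d)=\begin{cases}
\1_{R<d\leq2R}/(c(q)\log2)&\text{if }\chi=1,\\
\chi(d)\1_{d\leq R}/c(q)&\text{if }\chi=\chi_4.
\end{cases}
\end{gather*}
The number $q(n)$ has at most $3u$ prime factors above $N^{1/u}$. So by
(\ref{cq}) and Mertens' theorem,
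\begin{equation}
\label{majorant}
0\leq F\leq8^u\nu\quad\text{on }G_N
\end{equation}
for $u\geq20$ and large $N$. Put $\eta=e^{-Bu}+1/w$. Since $B$ is arbitrary, we
can make $\eta$ smaller than any fixed negative power of the constant $8^u$ in
(\ref{majorant}).

\begin{Lem}
\label{forms}
{\rm(i)} Let $L_1,\ldots,L_m$ be pairwise independent linear forms on $\Z^s$,
and let $u$ and $w$ be large in terms of them. Let each $\nu_i$ be either $1$ or
the function $\nu$ of a $w$-pure polynomial $q_i$. Then for large $N$,
$$
\E_{n\in G_N^s}\prod_{i=1}^m\nu_i(L_i(n))=1+O_{m,B}(\eta).
$$
{\rm(ii)} If $w$ is large in terms of $k$ and $q$ is $w$-pure, then
$$
\limsup_{R\to\infty}\limsup_{N\to\infty}\|T_R-1\|_{U^k}^{2^k}\ll_k1/w.
$$
\end{Lem}
\begin{proof}
Omit the indices with $\nu_i=1$. The cube $(-N/2,N/2)^s$ splits into boundedly
many convex pieces, on each of which $L_i(n)$ is represented in $G_N$ by
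$L_i(n)+b_i$ with a constant $b_i\ll N$. Fix a piece, and let
$\delta(d_1,\ldots,d_m)$ be the density of those $n\in\Z^s$ with
$d_i\mid q_i(L_i(n)+b_i)$ for all $i$. We compare it with
$\delta_0(d_1,\ldots,d_m)=\prod_i\rho_i(d_i)/d_i$.

Both functions are multiplicative. They agree at $(p^{j_1},\ldots,p^{j_m})$
unless $p>w$ and at least two exponents are positive. In that case both are at
most $4p^{-j-j'}$, where $j,j'$ are the two largest exponents, because any two
of the forms are independent modulo $p$. Dividing the local power series, we get
$\delta=\delta_0*g$, where the non-constant coefficients of $g$ at $p$ have
absolute sum $O_m(p^{-2})$ and vanish for $p\leq w$. Hence
\begin{equation}
\label{gsum}
\sum_{e\not=(1,\ldots,1)}|g(e)|\ll_m1/w,
\end{equation}
and $|g|$ has a summable majorant independent of the $b_i$.

In particular $E_p=(1+O_m(p^{-2}))\prod_i\int f_p(q_i(x))\,dx$, so (i) follows
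from Lemma \ref{sieve}.

For (ii), take all $q_i=q$. The function $T_R$ is periodic, and the mean value
of $\prod_iT_R(L_i(n)+b_i)$ is
$$
\sum_eg(e)\prod_{i=1}^m\sum_d\frac{\lambda_R(e_id)\rho(d)}{d}.
$$
By Lemma \ref{mean} the inner sum is $O_q(1)$, and tends to $\chi(e_i)$ as
$R\to\infty$. By dominated convergence and (\ref{gsum}), the mean value is
$1+O_m(1/w)$ for large $R$, uniformly in the $b_i$. Expanding the Gowers norm
gives (ii).
\end{proof}

The following is the generalized von Neumann inequality of \cite{GT10}. We give
the proof because we need the error to be a power of $\eta$.

\begin{Lem}
\label{neumann}
In the setting of Lemma \ref{forms}(i), let $m\geq3$ and let $g_1,\ldots,g_m$ be
real functions with $|g_i|\leq\nu_i':=(1+\nu_i)/2$. Then
$$
\Big|\E_{n\in G_N^s}\prod_{i=1}^mg_i(L_i(n))\Big|^{2^{m-1}}\ll_{m,B}\|g_1\|_{U^{m-1}}^{2^{m-1}}+\eta^{1/2}.
$$
\end{Lem}
\begin{proof}
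Choose $e_i\in\Z^s$ with $L_j(e_i)=0$ exactly when $j=i$. Replace $n$ by
$n+\sum_ix_ie_i$ and average over $x_i\in G_N$. The $i$th factor now involves
every $x_j$ except $x_i$. For $j=2,\ldots,m$ in turn, bound the copies of $g_j$
by $\nu_j'$ and apply the Cauchy--Schwarz inequality with this weight, doubling
$x_j$ into $x_j^0,x_j^1$. The left-hand side is then
$$
\ll\E_{n,x^0,x^1}\,V\prod_{\omega\in\{0,1\}^{m-1}}g_1(\ell_\omega),\qquad
\ell_\omega=L_1\Big(n+\sum_{j\geq2}x_j^{\omega_j}e_j\Big),
$$
where $V$ is the average over $x_1$ of the product of all the copies of
$\nu_2',\ldots,\nu_m'$. In these averages, and in the expansion of
$\E(V-1)^2\prod_\omega\nu_1'(\ell_\omega)$, different forms involve different
sets of $x$-variables. So Lemma \ref{forms}(i) applies, and the last expectation
is $O(\eta)$. Hence $V$ may be replaced by $1$ at a cost of $O(\eta^{1/2})$.
\end{proof}

We use the terminology of \cite{GT12a}. A \emph{nilsequence of complexity at
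most $C$} is a function $\Phi(n)=\varphi(g(n)\Gamma)$, where $G/\Gamma$ is a
filtered nilmanifold of dimension and degree at most $C$ with a $C$-rational
Mal'cev basis, $g$ is a polynomial sequence, $|\varphi|\leq1$, and $\varphi$ has
Lipschitz norm at most $C$. By the inverse theorem of Green, Tao and Ziegler
\cite{GTZ}, a function on $G_N$ which is bounded by $1$ and has $U^k$ norm at
least $\delta$ has correlation $\gg_{k,\delta}1$ with a nilsequence of
complexity $O_{k,\delta}(1)$. See \cite[\S4]{FH} for the formulation on cyclic
groups.

The next lemma is the transference step. Its first half is the densification
argument of Conlon, Fox and Zhao \cite{CFZ}, as adapted to Gowers norms in
\cite{DK,TT}. Its second half uses the device that Manners \cite{Man} calls
stashing.

\begin{Lem}
\label{transfer}
For $k\geq2$ there is $C_k$ with the following property. Let $0<\delta\leq1$,
and let $g,\mu$ be real functions on $G_N$ with
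$$
|g|\leq\mu,\qquad\|\mu-1\|_{U^{2k}}\leq(\delta/2)^{C_k},\qquad\|g\|_{U^k}\geq\delta.
$$
Then there are nilsequences $\Phi_\omega$ of complexity $O_{k,\delta}(1)$ with
$$
\Big|\E_{x,h}\,g(x)\prod_{\omega\in\{0,1\}^k\setminus\{0\}}\Phi_\omega(x+\omega\cdot h)\Big|\gg_{k,\delta}1.
$$
\end{Lem}
\begin{proof}
Put $\xi=\|\mu-1\|_{U^{2k}}$. Consider
$I=\E_{x,h}\prod_\omega g_\omega(x+\omega\cdot h)$, where $g_0=g$ and each
$g_\omega$ is bounded by $\mu$ or by $1$. Initially all $g_\omega=g$. For a
vertex $\omega\not=0$ write $I=\E\,g_\omega D$, where $D(x)$ is the average of
the other factors over the cubes having $x$ at the vertex $\omega$.

Suppose $|g_\omega|\leq\mu$. Let $D_+\geq|D|$ be formed in the same way from the
majorants. Each of $\E(\mu-1)D^2$, $\E D_+$ and $\E D_+^2$ is a Gowers inner
product of order $2k$. The Gowers--Cauchy--Schwarz inequality therefore gives
$\E(\mu-1)D^2\ll\xi$ and $\E(D_+-1)^2\ll\xi$. Let $D'$ be the truncation of $D$
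to $[-1,1]$. Since $|D-D'|\leq|D_+-1|$,
$$
I^2\ll\E\,\mu D^2=\E\,D'D+O(\xi^{1/2}).
$$
We replace $g_\omega$ by $D'$. After doing this at every $\omega\not=0$, we have
$|g_\omega|\leq1$ for all $\omega\not=0$ and $|I|\gg_{k,\delta}1$, provided that
$C_k$ is large.

Now go through the vertices $\omega\not=0$ again, allowing complex values. This
time $|D|\leq\E|g|\leq2$. Also $|I|^2\leq\E\,\overline DD$, which is the inner
product with $\overline D$ in place of $g_\omega$. The $2^k-1$ non-zero forms
$\omega'\cdot h$ are pairwise independent. So the usual von Neumann inequality
for bounded functions, applied in $h$ for each $x$, gives
$|I|^2\leq2\|D\|_{U^{2^k-2}}$. By the inverse theorem
$|\E\,\Phi_\omega D|\gg_{k,\delta}1$ for a nilsequence $\Phi_\omega$ of bounded
complexity, and we replace $g_\omega$ by $\Phi_\omega$.
\end{proof}

We come to the Type~I estimate. The scheme of the proof is that of
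\cite{GT12b}, and residue classes which vary with the modulus also occur in
\cite{ST}. To handle the weight $\rho(d)$ without losing a logarithm, we write
the moduli as values of binary quadratic forms. A parametrization of this kind
is used for the function $r$ in \cite{Ma2}.

\begin{Lem}
\label{typeI}
For each integer $C\geq2$ there is $0<\gamma<1/5$ with the following property.
Let $q$ be $w$-pure, let $\Phi$ be a nilsequence of complexity at most $C$, and
let $1\leq K\leq\sqrt N$. Then there are a partition of $(-N/2,N/2)\cap\Z$ into
at most $K^{1/20}$ progressions of common difference at most $K^{1/20}$, and a
function $\Phi^\sharp$, bounded by $1$ and constant on each of them, such that
$$
\sum_{D<d\leq2D}\bigg|\sum_{\substack{n\in I_d\\ d\mid q(n)}}\big(\Phi(n)-\Phi^\sharp(n)\big)\bigg|\ll_{q,C}NK^{-\gamma}
$$
for all $K\leq D\leq N/K$ and all intervals $I_d\subseteq(-N/2,N/2)$.
\end{Lem}
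\begin{proof}
Only the number of roots modulo $d$ will matter, not their position, so we
translate the range of $n$ to $[1,N]$. There are $O_q(D)$ pairs $(d,b)$ with
$D<d\leq2D$ and $b$ a root modulo $d$, and each accounts for $O(N/D)$ values of
$n$. Thus the bound $O_q(N)$ is trivial, and we may assume that $K$ is large in
terms of $q$ and $C$. Exponents written $O(1)$ depend only on $C$.

Let $A$ be large in terms of $C$, and $\gamma$ small in terms of $A$ and $C$. We
apply the factorization theorem \cite[Theorem 1.19]{GT12a}, in the form derived
in \cite[\S2]{GT12b}. It gives a number $M$ with
$K^\gamma\leq M\leq K^{O_{A,C}(\gamma)}$, and a partition of $[1,N]$ into
$O(M^3)$ progressions $P$ of common difference at most $M$, such that
$$
\Phi(n)=\varphi_P(g_P(n)\Gamma_P)+O_C(1/M)\qquad(n\in P).
$$
Here $G_P/\Gamma_P$ has dimension and degree at most $C$ and an
$M^{O(1)}$-rational basis, $|\varphi_P|\leq1$, the Lipschitz norm of $\varphi_P$
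is at most $M^{O(1)}$, and $(g_P(n)\Gamma_P)_{n\leq N}$ is totally
$M^{-A}$-equidistributed. Put $\Phi^\sharp=\int\varphi_P$ on $P$. It suffices to
show, for each $P$, that
$$
\sum_{(d,b)}\bigg|\sum_{\substack{n\in P\cap I_d\\ n\equiv b\bmod d}}
\Big(\varphi_P(g_P(n)\Gamma_P)-\int\varphi_P\Big)\bigg|\leq M^{-4}N.
$$

Suppose not. Then for at least $M^{-O(1)}D$ pairs the inner sum is at least
$M^{-O(1)}N/D$ in absolute value. For such a pair the range of summation is a
progression $n=b'+\ell dx$, $1\leq x\leq N'$, with $\ell\leq M$, $|b'|\leq N$ and
$M^{-O(1)}N/D\leq N'\ll N/D$. By the quantitative Leibman theorem
\cite[Theorem 2.9]{GT12a}, there is a non-trivial horizontal character $\xi$ of
size at most $M^{O(1)}$ such that $x\mapsto\xi(g_P(b'+\ell dx))$ has
$C^\infty[N']$ norm at most $M^{O(1)}$. By the pigeonhole principle we may
suppose that $\xi$ and $\ell$ are the same for all our pairs. Write
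$\xi(g_P(n))\equiv\sum_{j\leq C}\alpha_jn^j\bmod1$. Passing from binomial to
monomial coefficients, we obtain
\begin{equation}
\label{coefficients}
\Big\|C!\,(\ell d)^j\sum_{i\geq j}\binom ij\alpha_i(b')^{i-j}\Big\|\leq M^{O(1)}(D/N)^j\qquad(1\leq j\leq C),
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer.

We claim that some positive integer $\ell'\leq M^{O(1)}$ satisfies
\begin{equation}
\label{claim}
\|\ell'\alpha_i\|\leq M^{O(1)}N^{-i}\qquad(1\leq i\leq C).
\end{equation}
Suppose that this has been achieved for all $i>j$, and put
$\beta=C!\,\ell^j\ell'\alpha_j$. As $|b'|\leq N$, (\ref{coefficients}) gives
$$
\|\beta d^j\|\leq\eps:=M^{O(1)}(D/N)^j
$$
on a set of $d\in(D,2D]$ with $\sum\rho(d)\geq M^{-O(1)}D$.

Now $\rho(d)\leq(1*\chi_q)(d)$, the number of ideals of norm $d$ in the
splitting field of $q$. Multiply such an ideal by a fixed ideal of the inverse
class, and choose a generator whose two conjugates are $O_q(\sqrt d)$. This maps
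the ideals injectively to solutions of $|\mathcal Q(x,y)|=d$ with
$x,y\ll_q\sqrt D$, where $\mathcal Q$ runs over a fixed finite list of
irreducible integral binary quadratic forms. Hence for some $\mathcal Q$ and
some $y$ we have $\|\beta\mathcal Q(x,y)^j\|\leq\eps$ for at least
$M^{-O(1)}\sqrt D$ integers $x\ll_q\sqrt D$.

By \cite[Lemma 4.5]{GT12a}, if a polynomial of bounded degree lies in an arc of
length $\eps'\leq\delta/2$ modulo $1$ for $\delta Y$ of the integers in $[1,Y]$,
then its multiple by some positive integer $\ll\delta^{-O(1)}$ has
$C^\infty[Y]$ norm $\ll\eps'\delta^{-O(1)}$. This applies after a translation of
$x$, since $D$ and $N/D$ exceed a large power of $M$. Our polynomial has degree
$2j$ and leading coefficient $\beta\mathcal Q(1,0)^j$. So
$$
\|\ell''\beta\|\leq M^{O(1)}\eps D^{-j}=M^{O(1)}N^{-j}
$$
for a positive integer $\ell''\leq M^{O(1)}$. By downward induction on $j$ we get
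(\ref{claim}).

Thus the non-trivial horizontal character $\ell'\xi$, of size at most
$M^{O(1)}$, varies along $g_P(n)$ by at most $1/10$ for $n\leq M^{-O(1)}N$. For
large $A$ this contradicts total $M^{-A}$-equidistribution.
\end{proof}

To use the lemma we need sums over its progressions. Let
$P=\{n\in J:\,n\equiv b\bmod Q\}$ be one of them, where $J$ is a real interval.
For $K\leq D\leq N/K$,
\begin{equation}
\label{major}
\sum_{D<d\leq2D}\chi(d)\sum_{\substack{n\in P\cap I_d\\ d\mid q(n)}}1
=\sum_{D<d\leq2D}\frac{\chi(d)\rho_{Q,b}(d)}{Qd}|J\cap I_d|+O_q(QN/K),
\end{equation}
where $|\cdot|$ denotes length.

\begin{Lem}
\label{nil}
Let $\chi=1$, let $q$ be $w$-pure and let $C\geq2$. Then
\begin{equation}
\label{orth}
\lim_{R\to\infty}\limsup_{N\to\infty}\ \sup_{\Phi,I}\frac1N\Big|\sum_{n\in I}(F(n)-T_R(n))\Phi(n)\Big|=0,
\end{equation}
where $\Phi$ runs over nilsequences of complexity at most $C$, and $I$ over
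subintervals of $(-N/2,N/2)$.
\end{Lem}
\begin{proof}
Let $B_D(n)$ be the number of divisors of $q(n)$ in $(D,2D]$. Apply Lemma
\ref{typeI} with $K=R$ and $I_d=I$. For $R\leq D\leq N/R$, Lemma \ref{mean} shows
that (\ref{major}) equals
$$
Q^{-1}c_{Q,b}|J\cap I|\log2+O_q(QNR^{-1/3}).
$$
The main term does not depend on $D$. Summing over the progressions, we find
\begin{equation}
\label{blocks}
\sum_{n\in I}(B_D(n)-B_R(n))\Phi(n)\ll_{q,C}NR^{-\gamma}.
\end{equation}
Let $j_0$ be maximal with $Y:=2^{j_0}R\leq N/R$, so that $j_0\sim\log N/\log2$. Up
to an error of at most $1$, $\tau(q(n))$ is twice the number of divisors
$d\leq\sqrt{|q(n)|}$. The pairs $(n,d)$ with $d\mid q(n)$ and either $d\leq R$ or
$Y<d\ll_qN$ number $O_{q,R}(N)$. So do those with $\sqrt{|q(n)|}<d\leq Y$, since
then $n\ll_qd$. Therefore
$$
\sum_{|n|<N/2}\Big|\tau(q(n))-2\sum_{0\leq j<j_0}B_{2^jR}(n)\Big|\ll_{q,R}N.
$$
Divide by $2c(q)\log N$ and use (\ref{blocks}). The upper limit in (\ref{orth})
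is then $O_{q,C}(R^{-\gamma})$.
\end{proof}

The rest of this section uses the hypothesis $\chi=1$ only through (\ref{orth}),
until its last paragraph.

\begin{Lem}
\label{uniform}
Let $k\geq2$ and $0<\eps<1$. If $w$ is large in terms of $k$ and $\eps$, then
every $w$-pure $q$ satisfies
$$
\limsup_{N\to\infty}\|F-1\|_{U^k}\leq\eps.
$$
\end{Lem}
\begin{proof}
Put $g=(F-1)/(2\cdot8^u)$, $\mu=(1+\nu)/2$ and $\delta=\eps/(2\cdot8^u)$. Then
$|g|\leq\mu$, and $\|\mu-1\|_{U^{2k}}\ll_{k,B}\eta^{1/4^k}$ by Lemma
\ref{forms}(i). Choose $B$ large in terms of $k$, and then $u$ large in terms of
$k$ and $\eps$. For all large $w$ the condition on $\mu$ in Lemma \ref{transfer}
holds.

Suppose that $\|F-1\|_{U^k}>\eps$ for arbitrarily large $N$. For these $N$,
$$
\Big|\E_{x,h}(F(x)-1)\prod_{\omega\not=0}\Phi_\omega(x+\omega\cdot h)\Big|\geq\delta',
$$
where $\delta'>0$ and the bound on the complexity depend only on $k$ and $\eps$.
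Write $F-1=(T_R-1)+(F-T_R)$. The first part contributes at most
$\|T_R-1\|_{U^k}$. By Lemma \ref{forms}(ii) this is below $\delta'/3$ if $w$ is
large in terms of $\delta'$, and then $R$ and $N$ are large. For fixed $h$, the
product of the $\Phi_\omega$ is a nilsequence of bounded complexity on each of at
most $2^k$ intervals of $x$. So by (\ref{orth}) the second part also contributes
less than $\delta'/3$ for large $R$ and $N$. This is a contradiction.
\end{proof}

\begin{Lem}
\label{count}
Let $L_1,\ldots,L_t$ be the linear parts of the $\psi_i$, and let $0<\eps<1$.
Suppose that $w$ is large in terms of $\eps$, $\Omega$ and the $L_i$. Then for
any $w$-pure $\tilde q_1,\ldots,\tilde q_t$, any fixed $b\in\R^s$ and all large
$Y$,
$$
\sum_{n\in(Y\Omega+b)\cap\Z^s}\prod_{i=1}^tf(\tilde q_i(L_i(n)))
=(1+O(\eps))\vol(\Omega)Y^s(\log Y)^{\kappa t}\prod_{i=1}^t2c(\tilde q_i).
$$
\end{Lem}
\begin{proof}
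We have $s\geq2$, so after a unimodular change of variables no $L_i$ is a
multiple of a coordinate. The summand is non-negative. Approximating $\Omega$
from inside and outside by finite unions of boxes, we may suppose that $\Omega$
is a box and $b=0$. Take a prime $N\asymp Y$ so large that the coordinates and
the $L_i$ lie in $(-N/2,N/2)$ on $Y\Omega$.

Let $F_i$ belong to $\tilde q_i$, and write
$\prod_iF_i-1=\sum_j(F_j-1)\prod_{i<j}F_i$. The indicator of the box is a
product of $s$ bounded functions of single coordinates. So Lemma \ref{neumann},
with $m=s+t$, and (\ref{majorant}) give
\begin{align*}
&\E_{n\in G_N^s}\1_{Y\Omega}(n)\Big(\prod_{i=1}^tF_i(L_i(n))-1\Big)\\
&\qquad\ll_{m,B}8^{ut}\Big(\max_j\|F_j-1\|_{U^{m-1}}+\eta^{1/2^m}\Big).
\end{align*}
Choose $B$, then $u$, and then $w$ large. By Lemma \ref{uniform} the right-hand
side becomes as small as we wish.
\end{proof}

We now return to the given polynomials $q_i$, and put $P_i=q_i\circ\psi_i$. Fix
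$\eps>0$. Take $w$ so large that the $q_i$ are $w$-good and Lemma \ref{count}
applies. The products
$$
\prod_{p>w}\Big(1-\frac1p\Big)^\kappa\int_{\Z_p}f_p(q_i(x))\,dx
=\prod_{p>w}\Big(1+\frac{\chi(p)\chi_{q_i}(p)}p+O(p^{-2})\Big)
$$
converge, and we may also suppose that they are $1+O(\eps)$. Define
$$
\mathcal G(n)=\prod_{p\leq w}\prod_{i=1}^tf_p(P_i(n)),
$$
which is an integrable function on $\prod_{p\leq w}\Z_p^s$.

Let $J\geq3$ and $W=\prod_{p\leq w}p^J$. Call a class $b\in(\Z/W\Z)^s$
\emph{regular} if $p^{J-1}\nmid P_i(b)$ for all $i$ and all $p\leq w$. For such a
class let $m_i>0$ be the $w$-smooth part of $P_i(b)$, and put
$$
\tilde q_i(x)=\frac{q_i(Wx+\psi_i(b))}{m_i}\in\Z[x].
$$
This polynomial is $w$-good, has no root modulo any $p\leq w$, and is constant
modulo $4$. Also $P_i(Wn+b)=m_i\tilde q_i(L_i(n))$. If all the $\tilde q_i$ are
$w$-pure, then by Lemma \ref{count} and (\ref{cq}) the class $b$ contributes
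\begin{equation}
\label{regular}
(1+O_t(\eps))\frac{\mathcal G(b)}{W^s}\vol(\Omega)X^s\,2^t(\log X)^{\kappa t}\prod_{p\leq w}\Big(1-\frac1p\Big)^{\kappa t}
\end{equation}
to $\sum_{n\in X\Omega\cap\Z^s}\prod_if(P_i(n))$, for large $X$.

For the irregular classes we use Lemma \ref{sieve} with $N=X$, $m=t$, $B=1$ and
$u=20t$, noting that $\prod_if(P_i(n))\leq8^{ut}\mathcal G(n)H(n)$. The $n$ with
$p^{v_p(P_i(n))}>X^{1/(20w)}$ for some $i$ and some $p\leq w$ form a proportion
$O(X^{-1/(20w)})$ of all $n$, because $q_i$ has simple roots. They are
negligible. Group the other $n$ according to the valuations $v_p(P_i(n))$,
$p\leq w$. There are $(\log X)^{O_{w,t}(1)}$ groups, and each is a set $\A$ as in
Lemma \ref{sieve}. As in the proof of Lemma \ref{forms},
\begin{equation}
\label{Ep}
E_p=(1+O(p^{-2}))\prod_{i=1}^t\int_{\Z_p}f_p(q_i(x))\,dx\qquad(p>w).
\end{equation}
Hence the irregular classes contribute
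\begin{equation}
\label{irregular}
\ll X^s(\log X)^{\kappa t}\Big(\int_{\text{irregular}}\mathcal G(n)\,dn+o(1)\Big),
\end{equation}
with a constant independent of $J$. The integral tends to $0$ as $J\to\infty$.

Finally let $\chi=1$. Then every $\tilde q_i$ is $w$-pure, and
$\prod_{p\leq w}(1-1/p)^t\int\mathcal G=\prod_{p\leq w}\beta_p$. By (\ref{Ep}) we
have $\beta_p=1+\sum_i\chi_{q_i}(p)/p+O(p^{-2})$, so $\prod_p\beta_p$ converges
to a positive limit. Sum (\ref{regular}) over the regular classes and add
(\ref{irregular}). Letting $X\to\infty$, then $J\to\infty$, then $w\to\infty$ and
finally $\eps\to0$, we obtain Theorem \ref{divisor}.\qed

\section{Proof of Theorem \ref{squares}}

Now $\chi=\chi_4$, so that $r(m)=4f(m)$ for $m>0$. The main term has no
logarithm, and the divisors near the square root can no longer be discarded by
counting them. We use the oscillation of $\chi$ instead. This idea goes back to
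Hooley \cite{Ho57,Ho79}; see also de la Bret\`eche and Tenenbaum \cite{BT}. For
$R>1$ and $m\not=0$ define
$$
S_R(m)=\sum_{\substack{d\mid m\\ \sqrt{|m|}/R\leq d\leq R\sqrt{|m|}}}\chi(d).
$$

\begin{Lem}
\label{middle}
For fixed $R$ and a fixed $w$-pure $q$,
$$
\sum_{|n|\leq N}|S_R(q(n))|=o(N).
$$
\end{Lem}
\begin{proof}
By symmetry we may restrict to $n\geq1$. Implied constants may depend on $q$ and
$R$. Let $c^+(q)$ be the constant (\ref{cq}) formed with $\chi=1$, so that
$\sum_{d\leq x}\rho(d)\sim c^+(q)x$.

Hooley \cite{Ho64} proved that for a primitive irreducible polynomial of degree
at least two, the fractions $b/d$, with $b$ a root modulo $d$, are uniformly
distributed modulo $1$ when ordered by $d$. So the points $(d/N,n/d)$ with
$d\mid q(n)$ have asymptotic density $c^+(q)N$ in every bounded rectangle of the
positive quadrant. The region $\{(x,v):\,0<xv\leq1,\ v_1<v\leq v_2\}$ has area
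$\log(v_2/v_1)$, and $\sqrt{q(n)}/n$ tends to a positive limit. Therefore, for
every bounded interval $I$,
\begin{equation}
\label{hooley}
\Big|\Big\{(n,d):\,1\leq n\leq N,\ d\mid q(n),\ \log\frac d{\sqrt{|q(n)|}}\in I\Big\}\Big|=(c^+(q)|I|+o(1))N.
\end{equation}
This holds for every polynomial which is pure in the sense of $\chi=1$.

Fix $z>w$, and let $m$ be the $z$-smooth part of $q(n)$. We also regard $m$ as a
random variable on $\prod_{p\leq z}\Z_p$, with expectation $\E$. Its valuations
are independent, and $p^j\mid m$ with probability $\rho(p)p^{-j}$. Put
$$
\Delta(m,v)=\sum_{\substack{d\mid m\\ |\log(d/\sqrt m)+v|\leq\log R}}\chi(d).
$$
Let $V=\prod_{p\leq z}p^J$, and call a class $b$ modulo $V$ regular if
$p^{J-1}\nmid q(b)$ for all $p\leq z$. On such a class $m$ is constant, and
$q(Vx+b)=mq_b(x)$ with $q_b$ $z$-pure in the sense of $\chi=1$. By (\ref{cq}),
$$
c^+(q_b)=c_z:=\frac{c^+(q)}{\E\,\tau(m)}\ll\frac1{\log z}.
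$$
Moreover
$$
|S_R(q(Vx+b))|\leq\sum_{d\mid q_b(x)}\Big|\Delta\Big(m,\log\frac d{\sqrt{|q_b(x)|}}\Big)\Big|,
$$
and $\Delta(m,\cdot)$ is a step function, so (\ref{hooley}) for $q_b$ evaluates
the sum of the right-hand side over $x$.

The same computation without $\chi$ controls the irregular classes. Of the
$(2c^+(q)\log R+o(1))N$ pairs $(n,d)$ occurring in our sum, the regular classes
account for $(2c_z\log R\,\E[\tau(m)\1_{\rm regular}]+o(1))N$. The difference of
the two constants tends to $0$ as $J\to\infty$. Consequently
$$
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N|S_R(q(n))|\ll\frac1{\log z}\,\E\int_\R|\Delta(m,v)|\,dv.
$$
It remains to show that the expectation is $o(\log z)$ as $z\to\infty$.

Put $\ell=\log\log z$, so that $\sum_{p\leq z}\rho(p)/p=\ell+O(1)$. Let
$\omega(m)$ be the number of distinct prime factors of $m$, and $\mathcal E$ the
event $\omega(m)>3\ell/2$. Since $\int|\Delta|\ll\tau(m)$, the complement of
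$\mathcal E$ contributes
$$
\ll(4/3)^{3\ell/2}\,\E\big[\tau(m)(3/4)^{\omega(m)}\big]\ll(\log z)^{\frac32\log\frac43+\frac12}\ll(\log z)^{0.94}.
$$

On $\mathcal E$ we use the second moment. For real $\theta$,
\begin{align*}
\E\Big|\sum_{d\mid m}\chi(d)d^{i\theta}\Big|^2
&\ll\exp\Big(\sum_{p\leq z}\frac{(1+\chi_q(p))(1+2\chi(p)\cos(\theta\log p))}p\Big)\\
&\ll(\log z)(\log(3+|\theta|))^{O(1)}.
\end{align*}
For the last step, note that $\chi$ and $\chi\chi_q$ are both non-principal. In
the terms containing the cosine, the primes above $\exp(\log^3(3+|\theta|))$
therefore contribute $O(1)$, by the prime number theorem in progressions and
partial summation. The smaller primes are estimated trivially. Plancherel's
theorem now gives
$$
\E\int_\R\Delta(m,v)^2\,dv\ll\int_\R\E\Big|\sum_{d\mid m}\chi(d)d^{i\theta}\Big|^2\frac{d\theta}{1+\theta^2}\ll\log z.
$$
The support of $\Delta(m,\cdot)$ has length $O(1+\log m)$, and
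$\E(\log m)^2\ll(\log z)^2$. By Chebyshev's inequality $\mathcal E$ has
probability $O(1/\ell)$. Two applications of the Cauchy--Schwarz inequality give
$$
\E\Big[\1_{\mathcal E}\int_\R|\Delta(m,v)|\,dv\Big]
\ll\big(\E[\1_{\mathcal E}(1+\log m)]\big)^{1/2}(\log z)^{1/2}\ll\ell^{-1/4}\log z.
$$
Both contributions are $o(\log z)$.
\end{proof}

\begin{Lem}
\label{nil4}
The relation (\ref{orth}) also holds for $\chi=\chi_4$.
\end{Lem}
\begin{proof}
Apart from $O_{q,R}(1)$ values of $n$ we have $q(n)>R^4$. As $q(n)$ is $1$ modulo
$4$, complementary divisors have the same value of $\chi$. Thus
$$
F(n)-T_R(n)=\frac{S_R(q(n))}{2c(q)}+\frac1{c(q)}\sum_{\substack{d\mid q(n)\\ R<d<\sqrt{q(n)}/R}}\chi(d).
$$
The first term contributes $o(N)$ by Lemma \ref{middle}.

For the second, cut $I$ at the vertex of the parabola $q$. On either part the
condition $q(n)>R^2d^2$ defines intervals $I_d$ which decrease with $d$. Divide
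the range of $d$ into blocks $(D,2D]$ with $D=2^jR\ll_qN/R$. To each block apply
Lemma \ref{typeI} with $K=\min(D,N/D)$. The weight $|J\cap I_d|/d$ in
(\ref{major}) is monotonic, and $c_{Q,b}=0$. So by Lemma \ref{mean} and partial
summation, (\ref{major}) is $O_q(QNK^{-1/3})$. Summing over the progressions, we
see that the block contributes $O_{q,C}(NK^{-\gamma})$. The sum over all blocks
is therefore
$$
\ll_{q,C}N\sum_{\substack{j\geq0\\ D=2^jR\ll_qN/R}}\big(D^{-\gamma}+(D/N)^\gamma\big)\ll_{q,C}NR^{-\gamma},
$$
which proves (\ref{orth}).
\end{proof}

Thus Lemmas \ref{uniform} and \ref{count}, and the estimates (\ref{regular}) and
(\ref{irregular}), are available for $\chi_4$. The number of solutions of
(\ref{system}) is $\sum_n\prod_ir(P_i(n))$. Those $n$ with some $P_i(n)<0$ lie on
boundedly many hyperplanes, so we may replace $r$ by $4f$ at a cost of
$X^{s-1+o(1)}$.

Consider a regular class $b$ modulo $W$. If some $\tilde q_i$ is $3$ modulo $4$,
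then $f$ vanishes at its positive values, and the class contributes $o(X^s)$.
Otherwise all the $\tilde q_i$ are $w$-pure and (\ref{regular}) applies. In both
cases the contribution is
$$
(1+O_t(\eps))\frac{\vol(\Omega)X^s}{W^s}\prod_{i=1}^t4\big(1+\chi(\tilde q_i(0))\big)f(m_i)+o(X^s).
$$
The local densities have the classical values
$$
r_2(m)=1+\chi(2^{-v_2(m)}m),\qquad r_p(m)=\Big(1-\frac{\chi(p)}p\Big)f_p(m)\quad(p>2).
$$
If $f(m_i)\not=0$, then the odd part of $m_i$ is $1$ modulo $4$. Hence, throughout
the class $b$,
$$
4\big(1+\chi(\tilde q_i(0))\big)f(m_i)=4\prod_{p\leq w}\Big(1-\frac{\chi(p)}p\Big)^{-1}\prod_{p\leq w}r_p(P_i(n)).
$$
The factor in front of the last product tends to $4L(1,\chi)=\pi$ as
$w\to\infty$. By (\ref{Ep}),
$$
\sigma_p=1+\sum_{i=1}^t\frac{\chi(p)\chi_{q_i}(p)}p+O(p^{-2}).
$$
So $\prod_p\sigma_p$ converges, and is zero only if one of its factors is zero.
We sum over the regular classes, use (\ref{irregular}), and take the limits in
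the same order as before. This gives the asymptotic formula.

Finally, $r_p$ is locally constant on $\Z_p\setminus\{0\}$ and positive at sums
of two squares. So a solution of (\ref{system}) over $\Z_p$ with non-zero
right-hand sides forces $\sigma_p>0$.\qed

\end{document}
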